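\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Gd}{\widehat{G}}
\newcommand{\Td}{\widehat{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\FF}{\mathsf{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Loc}{\mathrm{Loc}}
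\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Crit}{\mathrm{Crit}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\MF}{MF}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Arthur's multiplicity formula at Iwahori places]{ABV-packets and Arthur's multiplicity formula at Iwahori places over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we study the discrete automorphic spectrum of a split adjoint simple group, of any type, over any global function field. For the near equivalence class of a discrete Arthur parameter, we prove that the multiplicities depend on the Iwahori-spherical local components exactly as Arthur's multiplicity formula predicts, with the microlocal ABV-packets as local packets. The parameter may be non-tempered, and the ramification at the remaining places is arbitrary. Those places and Arthur's sign character enter through one representation of the global centralizer, which we do not compute. As applications, we obtain the closure ordering conjecture and a global form of the enhanced Shahidi conjecture for these local components, and we construct discrete automorphic representations from members of ABV-packets.
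\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be the function field of a smooth projective geometrically connected curve $X$ over $\mathbb F_q$, with adele ring $\mathbb A$ and Weil group $W_F$. Let $G$ be a split adjoint simple group. Fix a prime $\ell\nmid q$ and identify $k=\overline{\mathbb Q}_\ell$ with $\mathbb C$. Let $\Gd$ be the dual group over $k$ and $\g$ its Lie algebra. For an irreducible admissible representation $\pi$ of $G(\mathbb A)$, let $m(\pi)$ be its multiplicity in the discrete part of $L^2(G(F)\backslash G(\mathbb A))$.

A \emph{discrete Arthur parameter} is a conjugacy class of homomorphisms
\[\psi:\mathrm{Gal}(\overline F/F)\times \mathrm{SL}_2\to\Gd(k)\]
such that
\begin{enumerate}
\item $\psi$ is algebraic on $\mathrm{SL}_2$;
\item $\psi$ is continuous, semisimple and almost everywhere unramified on the Galois group;
\item the centralizer $S_\psi$ of $\psi$ in $\Gd$ is finite.
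\end{enumerate}
The Galois part is then pure of weight zero by \cite{Laf02}. Put
\[\phi_\psi(w)=\psi(w,d_w),\qquad d_w=\mathrm{diag}(|w|^{1/2},|w|^{-1/2}),\]
where $|\Fr_v|=q_v$ for an arithmetic Frobenius $\Fr_v$. The semisimple parts of the $\phi_\psi(\Fr_v)$, taken as Satake parameters, define a near equivalence class $c$ of representations of $G(\mathbb A)$. Let $\Psi(c)$ be the set of discrete Arthur parameters giving $c$. It is finite by the Chebotarev theorem and \cite{Vin96}.

Following \cite{ABV92}, Vogan \cite{Vog93} proposed a geometric definition of local Arthur packets, developed further in \cite{CFMMX22}. It attaches to $\pi_v$ a space of vanishing cycles $\rho_{\psi_v}(\pi_v)$, on which the centralizer of the localization $\psi_v$ acts. The ABV-packet $\Pi^{\mathrm{ABV}}_{\psi_v}$ consists of those $\pi_v$ with $\rho_{\psi_v}(\pi_v)\ne0$. If $\pi_v$ is \emph{Iwahori-spherical}, that is, if it has nonzero Iwahori-fixed vectors, this definition is unconditional (see Definition \ref{def rho}). It makes no reference to automorphic forms, which raises the following question.

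\begin{ques}\label{question}
Do ABV-packets describe the discrete automorphic spectrum?
\end{ques}

The expected answer combines the conjectures of Arthur and Vogan.

\begin{conj}[{\cite[\S 8]{Art89}, \cite{Vog93}}]\label{conj}
There are explicit sign characters $\varepsilon_\psi$ of $S_\psi$ such that, for every $\pi$ in the class $c$,
\[m(\pi)=\sum_{\psi\in\Psi(c)}\dim\Big(\varepsilon_\psi\otimes\bigotimes_v\rho_{\psi_v}(\pi_v)\Big)^{S_\psi}.\]
\end{conj}

For classical groups over number fields, Arthur \cite{Art13} obtained such a formula with packets defined by endoscopy. Hazeltine, Liu, Lo and Zhang \cite{HLLZ25} proved that for $\mathrm{Sp}_{2n}$ and split $\mathrm{SO}_{2n+1}$ these packets share a basic property of ABV-packets, the closure ordering $\phi_{\pi_v}\ge_C\phi_{\psi_v}$. They also related this property to the enhanced Shahidi conjecture for general groups. More recently, the two kinds of packets were identified for $p$-adic classical groups in \cite{CH+26}, assuming a twisted Kazhdan--Lusztig hypothesis. These results rest on transfer to $\mathrm{GL}_N$.

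Over function fields and for general $G$, V.~Lafforgue \cite{Laf18} attached Langlands parameters to cusp forms. Lafforgue and Zhu \cite{LZ18} described the cohomology of shtukas above an elliptic Langlands parameter by a representation of its centralizer. In \cite{OAI26}, cuspidal parameters are shown to come from Arthur parameters, using the Ramanujan--Arthur decomposition of a companion paper. For everywhere unramified cusp forms, discrete Arthur parameters are constructed in \cite{UAR26}. To our knowledge, none of these works relates the local components to local packets. Our main result does so at all Iwahori-spherical places.

\begin{thm}[\S\ref{sec proof}]\label{main}
Let $c$ be the class of a discrete Arthur parameter. Let $\Sigma_0$ be a finite set of places, possibly empty, and let $\pi_0$ be an irreducible smooth representation of $\prod_{v\in\Sigma_0}G(F_v)$. There are finite-dimensional representations $N_\psi(\pi_0)$ of $S_\psi$, for $\psi\in\Psi(c)$, such that
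\begin{equation}\label{formula}
m(\pi)=\sum_{\psi\in\Psi(c)}\dim\Big(N_\psi(\pi_0)\otimes\bigotimes_{v\notin\Sigma_0}\rho_{\psi_v}(\pi_v)\Big)^{S_\psi}
\end{equation}
for every $\pi=\pi_0\otimes\bigotimes'_{v\notin\Sigma_0}\pi_v$ in the class $c$ with all $\pi_v$ Iwahori-spherical.
\end{thm}

There is no restriction on $X$, on $q$, on the type of $G$ or on the ramification of $\pi_0$. The theorem has the following consequences (\S\ref{sec applications}).
\begin{enumerate}
\item The Iwahori-spherical components of a discrete representation in the class $c$ lie in ABV-packets, and so satisfy the closure ordering.
\item If one of these components is generic, then all of them are tempered.
\item Conversely, these components can be exchanged for other members of the ABV-packets, subject only to a condition on representations of $S_\psi$.
\item For each distinguished nilpotent orbit of $\g$, one gets an explicit lower bound for the multiplicities, on every curve.
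\end{enumerate}

Theorem \ref{main} falls short of Conjecture \ref{conj}, which predicts that one can take $N_\psi(\pi_0)=\varepsilon_\psi\otimes\bigotimes_{v\in\Sigma_0}\rho_{\psi_v}(\pi_v)$. We construct $N_\psi(\pi_0)$ but do not compute it. Nor do we prove that every discrete representation belongs to the class of a discrete parameter.

The proof has a global and a local part. The cohomology of shtukas is a sheaf on a scheme of pairs $(\sigma,\xi)$, where $\sigma$ is a parameter and $\xi\in\g$ plays the role of a Lefschetz operator. Each $\psi$ gives a point of this scheme. Let $\cA_\psi$ be the fibre there, and let $L^2(c)$ be the part of the discrete spectrum in the class $c$.

\begin{thm}[Theorem \ref{thm L2}]\label{intro L2}
At each sufficiently small level $K$, there is an isomorphism of Hecke modules
\[L^2(c)^K\cong\bigoplus_{\psi\in\Psi(c)}\cA_\psi^{S_\psi}.\]
\end{thm}

This treats cuspidal and residual representations together. The local part is Theorem \ref{thm local}. It says that the $\Ext$-algebra of the coherent Springer sheaf becomes a matrix algebra at an Arthur parameter, and that its simple module is made of the spaces $\rho_{\psi_v}(\pi_v)$. Formula \eqref{formula} then follows by Morita theory.

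We owe the method of \S\S\ref{sec lemmas}--\ref{sec vanishing} to \cite{OAI26}. There, the scheme of pairs $(\sigma,\xi)$, tests at many auxiliary places, a weight bound and tensor nilpotence are used to show that the support of a cusp form reaches the expected nilpotent orbit. We run this method in every cohomological degree and on the whole cohomology, and so obtain an isomorphism in place of a non-vanishing statement. The filtration of automorphic functions by $\xi$ is studied in \cite{GLR26}. Links between coherent sheaves on the stack of parameters and Vogan varieties appear in \cite{BCHN23,Tam26}. Among the results that we use, \cite{EX24,Xue20b,Zhu25} are cited as preprints.

The paper is organized as follows. In \S\ref{sec prelim}, we fix notation and state the results that we quote. In \S\ref{sec local}, we prove the local theorem, and in \S\ref{sec points} we apply it to $\cA_\psi$. In \S\ref{sec discrete}, we prove Theorem \ref{intro L2}. In \S\ref{sec proof}, we prove Theorem \ref{main}. The applications are in \S\ref{sec applications}.

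\section{Notation and preliminaries}\label{sec prelim}

We identify $\g$ with $\g^*$ by an invariant form. A Borel subgroup $B\subset\Gd$ has Lie algebra $\fb$ with nilradical $\fn$, whose roots are called positive. The image of $g\in B$ in the abstract Cartan $\Td$ is denoted by $g_B$. Sums $\bigoplus_W$ run over irreducible representations. Derived categories carry their dg enhancements.

In \S\S\ref{sec KL}--\ref{sec Springer}, \S\ref{sec local} and \S\ref{sec good}, we work at one place $v$ and write $q$ for $q_v$.

\subsection{Iwahori-spherical representations}\label{sec KL}
Let $\cH$ be the Iwahori--Hecke algebra of $G(F_v)$, with Bernstein subalgebra $\OO(\Td)$. We identify irreducible Iwahori-spherical representations with simple $\cH$-modules $L$. For $\tau\in\Td$, let $L_\tau$ be the generalized weight space.

Let $t\in\Gd$ be semisimple. Its centralizer $H$ is connected, since $\Gd$ is simply connected. Put $\fh=\mathrm{Lie}\,H$ and
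\[V=\{x\in\g:\Ad(t)x=qx\},\qquad V^*=\{\xi\in\g:\Ad(t)\xi=q^{-1}\xi\}.\]
The group $H$ has finitely many orbits on the Vogan variety $V$ and on $V^*$. The orbits on $V$ correspond to $L$-parameters, and $\ge_C$ is their closure ordering. Let $\mu_\tau$ be the projection
\[\widetilde V_\tau=\{(B,x):t\in B,\ t_B=\tau,\ x\in V\cap\fn\}\longrightarrow V.\]

\begin{thm}[{\cite{KL87}, \cite[Chapter 8]{CG97}; for (3), \cite{EM97,Mac26}}]\label{thm KL}\
\begin{enumerate}
\item The simple modules $L$ with central character $t$ correspond bijectively to the simple $H$-equivariant perverse sheaves $P_L$ which occur, up to shift, in some $\mu_{\tau*}k$. The total multiplicity of $P_L$ in $\mu_{\tau*}k$ is $\dim L_\tau$, and all its shifts have the parity of $\dim\operatorname{supp}P_L$.
\item The intersection complex of every orbit occurs. The zero orbit gives the spherical module with Satake parameter $t$.
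\item The vectors $(\dim L_\tau)_\tau$ are linearly independent.
\end{enumerate}
\end{thm}

Let $e_L$ be a primitive idempotent attached to $L$ in the finite-dimensional quotient of $\cH$ defined by $t$. On modules with another central character, we set $e_L=0$.

\subsection{ABV-packets}\label{sec ABV}
Let $\psi_v:W_{F_v}\times\mathrm{SL}_2^D\times\mathrm{SL}_2^A\to\Gd$ be a local Arthur parameter which is trivial on inertia and bounded on $W_{F_v}$, with centralizer $S_{\psi_v}$. Let $(x,h^D,x^-)$ and $(\xi^+,h,\xi)$ be the images of the two standard triples. Put $s=\psi_v(\Fr_v)$ and $t=s\,q^{(h^D+h)/2}$. Then $x\in V$, $\xi\in V^*$ and $[x,\xi]=0$. Consider the slice
\[\cT=x+\cT_0,\qquad \cT_0=V\cap\ker(\operatorname{ad}x^-),\qquad V=[\fh,x]\oplus\cT_0.\]
The cocharacter $h$ of $H$ contracts $\cT$ to $x$ and scales the linear function $\xi$. Hence $\cT$ is transversal to all orbits. The covector $(x,\xi)$ lies in the closed conormal bundle of no orbit other than $Hx$ (\cite[\S 6]{CFMMX22}). So $x$ is an isolated stratified critical point of $\xi|_{\cT}$, and by contraction it is the only one.

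\begin{defn}\label{def rho}
For a simple module $L$ with central character $t$, let $\rho_{\psi_v}(L)$ be the stalk at $x$ of the vanishing cycles of $P_L|_{\cT}$ along $\xi$. It lies in one degree, independent of $L$, and is a representation of $S_{\psi_v}$. We put $\rho_{\psi_v}(L)=0$ if $L$ has another central character, or if $\psi_v$ is nontrivial on inertia.
\end{defn}

The dimension of $\rho_{\psi_v}(L)$ is the multiplicity of the conormal bundle of $Hx$ in the characteristic cycle of $P_L$. Let $L_{\psi_v}$ correspond to the intersection complex of $Hx$, and write $e_{\psi_v}$ for its idempotent. Then $\rho_{\psi_v}(L_{\psi_v})$ is the trivial representation.

Now let $\psi$ be global. Its localization $\psi_v$ is obtained from the Frobenius semisimplification of the Weil--Deligne parameter at $v$. It is bounded by \cite[1.8.4]{Del80}. Suppose that inertia at $v$ acts unipotently. Then the monodromy operator is $x$, and
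\begin{equation}\label{eq tn}
\phi_\psi(\Fr_v)=tn,\qquad n\in S_{\psi_v}\text{ unipotent}.
\end{equation}
Indeed, an element which centralizes $\mathrm{SL}_2^A$, $t$ and $x$ also centralizes $s$ and $h^D$, hence $\psi_v$. For the same reason $S_\psi\subset S_{\psi_v}$, and $S_\psi$ commutes with $n$.

\subsection{The coherent Springer sheaf}\label{sec Springer}
Let $\Loc\subset\Gd\times\g$ be the complete intersection $\Ad(g)x=qx$. Let $\widetilde{\mathcal N}=\{(B,x):x\in\fn\}$, and let $\widetilde\Loc$ be the derived scheme of pairs $(g,\tilde x)\in\Gd\times\widetilde{\mathcal N}$ with $g\tilde x=q\tilde x$. Let $\bS$ be the direct image of $\OO_{\widetilde\Loc}$ on $\Loc$, and let $\bK$ be the structure sheaf of $\{x=0\}$. Let $\cC_v\subset D^b\mathrm{Coh}(\Loc/\Gd)$ be the thick subcategory generated by the $\bS\otimes W$, for $W\in\mathrm{Rep}(\Gd)$. The cohomological operators of the complete intersection form a natural map $\cG\to\cG\otimes\g[2]$. We regard them as the coordinates of a variable $\xi\in\g$.

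Let $\mathrm{Isoc}_v$ be the stack of $G$-isocrystals for $F_v$, and let $\mathrm{Nt}$ be the ind-proper map to it from the stack of local Iwahori shtukas. Let $Z_W$ be the central sheaf of \cite{Gai01}, pulled back to the latter stack. Bezrukavnikov's equivalence \cite{Bez16} identifies the affine Hecke category with equivariant coherent sheaves on the derived scheme $\widetilde{\mathcal N}\times_\g\widetilde{\mathcal N}$. It takes the central object $Z_W$ to $\Delta_*\OO\otimes W$, the logarithm of monodromy to $x$, and Frobenius to scaling by $q$. Its categorical trace of Frobenius gives the following.

\begin{thm}[\cite{BCHN24,Zhu25}]\label{thm trace}
There is a fully faithful exact functor $\cC_v\to\mathrm{Shv}(\mathrm{Isoc}_v)$ taking $\bS\otimes W$ to $\mathrm{Nt}_!Z_W$. On $\bS\otimes W'\otimes W''$, the actions of $x$ and $g$ on $W'$ correspond to the logarithm of monodromy and to the partial Frobenius of $Z_{W'}$. The functor identifies $\End(\bS)$ with $\cH$. Here $\OO(\Td)$ acts through the function $g_B$ on $\widetilde\Loc$, and the hyperspecial idempotent cuts out $\bK$.
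\end{thm}

By the derived Satake equivalence \cite{BF08}, there is a nonzero map $\epsilon:\mathrm{Sat}_{\mathbf 1}\to\mathrm{Sat}_{\g}[2](1)$, unique up to a scalar. Its nearby cycles give a map $Z(\epsilon):Z_{\mathbf 1}\to Z_\g[2](1)$.

\begin{lemma}\label{lem xi}
The map $\mathrm{Nt}_!Z(\epsilon)$ corresponds to a nonzero multiple of $\xi$.
\end{lemma}
\begin{proof}
The tangent complex of $\widetilde{\mathcal N}\to\g$ is $[\g/\fb\to\g/\fn]$. So the derived endomorphisms of $\Delta_*\OO$ have a filtration with graded pieces
\[R\Gamma\big(\Gd/B,\ \Sym^a\fn^*\otimes\textstyle\bigwedge^b(\g/\fb)\otimes\Sym^r(\g/\fn)\big)[-b-2r],\]
of weight $r-a$ for the scaling. The map $Z(\epsilon)$ has degree $2$, and its Tate twist is opposite to that of the monodromy, so it has weight $1$. This forces $r=1$ and $a=b=0$. Thus it lies in a subquotient of $\Hom_B(\fb,\g)$. This space is a line: such a map preserves a Cartan subalgebra and has every root as an eigenvector, and $\g$ is simple. Also $Z(\epsilon)\ne0$, because its direct image on the affine Grassmannian is $\epsilon$.

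The cohomological operator of the equation defining $\widetilde{\mathcal N}\times_\g\widetilde{\mathcal N}$ lies in the same line. The trace functor is given by pull and push through $\widetilde{\mathcal N}\times_\g\Loc$, where this equation becomes the equation of $\Loc$. So it takes that operator to $\xi$, which is nonzero on $\bK$.
\end{proof}

We rescale the invariant form used at $v$ so that the multiple is $1$.

\subsection{Cohomology of shtukas}
Fix a principal congruence subgroup $K_0$ at $\Sigma_0$. For a finite set of places $\Sigma$ disjoint from $\Sigma_0$, let $K_\Sigma$ be the level which is $K_0$ at $\Sigma_0$, Iwahori at $\Sigma$ and hyperspecial elsewhere. Put $U=X\setminus(\Sigma_0\cup\Sigma)$ and $C_\Sigma=C_c(G(F)\backslash G(\mathbb A)/K_\Sigma)$. For a finite set $I$ and $W\in\mathrm{Rep}(\Gd^I)$, let $H^j_{I,W}$ be the compactly supported cohomology of shtukas of level $K_\Sigma$ with Satake coefficients $W$, at a geometric generic point.

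\begin{thm}[\cite{Laf18,Xue20a,Xue20b}]\label{thm shtukas}\
\begin{enumerate}
\item The spaces $H^j_{I,W}$ are compatible with fusion of legs. For trivial $W$ they give $C_\Sigma$, in degree $0$.
\item $H^j_{I,W}$ is the stalk of an ind-lisse sheaf on $U^I$ of weights at most $j$, and $W_F^I$ acts on it, commuting with the Hecke operators.
\item It is finitely generated over the spherical Hecke algebra of any place of $U$. The action of $W_F^I$ is continuous modulo each ideal of finite codimension.
\item At a place $u$ of $U$, the spherical Hecke operators are the excursion operators of $\Fr_u$, and each leg satisfies the Eichler--Shimura relation.
\end{enumerate}
\end{thm}

We normalize the Satake isomorphism as in (4). Following Drinfeld (see \cite{LZ18}), put $\cA_\Sigma=\bigoplus_WH^*_{\{1\},W}\otimes W^*$, so that $H^*_{I,W}=(\cA_\Sigma\otimes W)^{\Gd}$. Let $\mathcal Y$ be the affine scheme of pairs $(\sigma,\xi)$, where $\sigma:W_F\to\Gd$ is a homomorphism of abstract groups and
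\[\Ad(\sigma(w))\xi=|w|^{-1}\xi\qquad(w\in W_F).\]
The action of $w$ on one leg, and the map $\epsilon$ on one leg, define actions of the matrix entries of $\sigma(w)$ and of $\xi$ on $\cA_\Sigma$. They commute, since they can be performed on different legs. So $\cA_\Sigma$ is a graded $\Gd$-equivariant $\OO(\mathcal Y)$-module, with $\xi$ in degree $2$ (see \cite[\S 2]{OAI26}).

By a \emph{support} we mean the closed subscheme $Y\subset\mathcal Y$ defined by the annihilator of a finitely generated, graded, $\Gd$-stable submodule. The entries of all the $\sigma(w)$ in one faithful representation send the generators into finitely many of the spaces $H^j_{\{1\},W}\otimes W^*$. By Theorem \ref{thm shtukas}(3), they therefore span a finite Hecke module in $\OO(Y)$. Hence $Y$ is of finite type, and its points over finite-dimensional $k$-algebras are continuous and unramified on $U$. Likewise $\OO(Y)^{\Gd\times\Gm}$ is finite over each spherical Hecke algebra, where $\Gm$ scales $\xi$.

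The next proposition combines the results above. Similar comparisons are made in \cite{OAI26} and, for Shimura varieties, in \cite{Zhu25}. Write $\cC_\Sigma=\bigotimes_{v\in\Sigma}\cC_v$ and $\bS_\Sigma=\boxtimes_{v\in\Sigma}\bS_v$, and similarly for $\bK$.

\begin{prop}\label{prop functor}
There are exact functors $\FF:\cC_\Sigma\to D(k)$, with an action of the Hecke operators away from $\Sigma$, such that $\FF(\cG\boxtimes\bK_u)=\FF(\cG)$ and
\begin{equation}\label{eq comparison}
H^*\FF(\bS_\Sigma\otimes W)\cong H^*_{\Sigma,W}=(\cA_\Sigma\otimes W)^{\Gd},\qquad W\in\mathrm{Rep}(\Gd^\Sigma).
\end{equation}
This isomorphism is Hecke equivariant. For $v\in\Sigma$, inertia at $v$ acts unipotently, and $g_v$, $x_v$, $\xi_v$ act as $\sigma(\Fr_v)$, the logarithm of the monodromy of $\sigma$ at $v$, and $\xi$.
\end{prop}
\begin{proof}
Let $\mathrm{Igs}$ be the perfect stack of $G$-bundles on $X\setminus\Sigma$ with $K_0$-level structure and an isomorphism with their Frobenius pullback. We require the bundles to be trivial on the punctured discs, locally on the base. Restriction to these discs gives $\mathrm{loc}:\mathrm{Igs}\to\prod_{v\in\Sigma}\mathrm{Isoc}_v$. By Beauville--Laszlo gluing, the pullback of $\mathrm{Nt}$ is the stack $\mathrm{Sht}_s$ of shtukas of level $K_\Sigma$ with one leg at a geometric point above each $v\in\Sigma$.

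Put $\FF(\cG)=R\Gamma_c(\mathrm{Igs},\mathrm{loc}^!\cG)$, where $R\Gamma_c$ is the partially defined left adjoint of $!$-pullback from a point. By ind-proper base change, $\FF(\bS_\Sigma\otimes W)$ exists and equals $R\Gamma_c(\mathrm{Sht}_s,\boxtimes_vZ_{W_v})$ for $W=\boxtimes_vW_v$. So $\FF$ is defined on $\cC_\Sigma$. Base change at hyperspecial level gives $\FF(\cG\boxtimes\bK_u)=\FF(\cG)$.

By the local model, $\boxtimes_vZ_{W_v}$ is the sheaf of nearby cycles along a trait in $X^\Sigma$. Nearby cycles commute with compactly supported direct image on stacks of shtukas \cite{Sal23,EX24}. So the specialization map to $H^*_{\Sigma,W}$ is bijective. These references let the legs degenerate to one place. As in \cite{OAI26}, we apply them to the Weil restriction along a map $X\to\mathbb P^1$ which has an \'etale fibre containing $\Sigma$.

To compare operators, write $W_v=W'\otimes W''$ and give each factor its own leg. Take one trait for each leg, normalized in $\overline F$. The specialization map is the restriction from the strict henselization of their product to the locus where all legs are generic. This locus is irreducible, and the cohomology sheaf is constant on it \cite{Xue20b}. So the map is canonical. It therefore commutes with the inertia and the partial Frobenius of each leg, with $\epsilon$, and with Hecke correspondences. Theorem \ref{thm trace} and Lemma \ref{lem xi} identify these operators on the special fibre.
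\end{proof}

\section{Structure of $\bS$ at an Arthur parameter}\label{sec local}

In this section, we prove the local theorem. Keep the notation of \S\ref{sec ABV}. Let
\[\cE=\bigoplus_W\Ext^*(\bS,\bS\otimes W)\otimes W^*\]
be the non-equivariant $\Ext$-algebra of $\bS$. It is a finite algebra over the functions on $\mathfrak X=\Gd\times\g\times\g$, where the last factor acts by cohomological operators. Write $\cE_y$ for its fibre at $y\in\mathfrak X$.

\begin{thm}\label{thm local}
Let $n\in S_{\psi_v}$ be unipotent, let $y=(tn,x,\xi)$, and let $\Gamma\subset S_{\psi_v}$ be a finite subgroup commuting with $n$. Then $\cE_y$ is a matrix algebra, in which $e_{\psi_v}$ has rank one. For each simple module $L$, there is an isomorphism of representations of $\Gamma$
\[e_L\,\cE_y\,e_{\psi_v}\cong\rho_{\psi_v}(L).\]
\end{thm}

We use matrix factorizations of the function
\[\mathsf w(g,x',\xi')=\langle\xi',\Ad(g)x'-qx'\rangle\]
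on $\mathfrak X$. A coherent complex $\cG$ on $\Loc$ is a dg module over the Koszul algebra of the equation of $\Loc$, with odd generators $\eta_{\xi'}$. It gives the factorization $\MF(\cG)=(\cG\otimes\OO(\g),d+\eta_{\xi'})$, and $\cE=H^*\End(\MF(\bS))$ (see \cite{Isi13}). The critical scheme $\Crit$ of $\mathsf w$ is given by
\[\Ad(g)x'=qx',\qquad\Ad(g)\xi'=q^{-1}\xi',\qquad[x',\xi']=0.\]
Put $y_0=(t,x,\xi)$ and $\fL=\{t\}\times\cT\times(\xi+\cT_0^\perp)$, the orthogonal being taken in $\g$. Then $\dim\fL=\dim\Gd$ and $\mathsf w|_{\fL}=0$.

\subsection{Two lemmas}

\begin{lemma}\label{lem MB}
The scheme $\Crit$ is smooth of dimension $\dim\Gd$ at $y_0$. It meets $\fL$ only at $y_0$, and the two tangent spaces there meet in $0$.
\end{lemma}
\begin{proof}
A tangent vector $(a,\dot x,\dot\xi)$ to $\Crit$ at $y_0$, with $g=\exp(a)t$, satisfies
\begin{gather*}
q[a,x]+(\Ad t-q)\dot x=0,\qquad q^{-1}[a,\xi]+(\Ad t-q^{-1})\dot\xi=0,\\
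[\dot x,\xi]+[x,\dot\xi]=0.
\end{gather*}
Modulo the tangent space of the $\Gd$-orbit, we may assume $a\in\fh$. Comparing eigenspaces of $\Ad t$, we get $[a,x]=[a,\xi]=0$, $\dot x\in V$ and $\dot\xi\in V^*$.

The last equation says that $(\dot x,\dot\xi)$ is a $1$-cocycle for the commuting operators $\operatorname{ad}x$ and $\operatorname{ad}\xi$ on $\g$. Decompose $\g$ under $\mathrm{SL}_2^D\times\mathrm{SL}_2^A$. By the K\"unneth formula, $H^1$ is spanned by two kinds of classes: $(\dot x,0)$ with $\dot x$ of lowest weight for both factors, and $(0,\dot\xi)$ with $\dot\xi$ of highest weight for both. The eigenvalues of $\Ad t$ have absolute value at most $1$ on the first kind and at least $1$ on the second. So $V\oplus V^*$ does not contribute, and
\begin{equation}\label{eq coboundary}
(\dot x,\dot\xi)=([b,x],[b,\xi])\quad\text{for some }b\in\fh.
\end{equation}
Let $S$ be the stabilizer of $y_0$. We have shown that the map $\Gd\times S\to\Crit$, $(\gamma,s')\mapsto\gamma\cdot(s't,x,\xi)$, is surjective on tangent spaces at the identity. So $\Crit$ is smooth at $y_0$. Its tangent space is the direct sum of $\g/\mathrm{Lie}\,S$ and $\mathrm{Lie}\,S$.

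If $(0,\dot x,\dot\xi)$ is also tangent to $\fL$, then $\dot x\in[\fh,x]\cap\cT_0=0$ by \eqref{eq coboundary}. Then $\dot\xi\in V^*$ is orthogonal to both $[\fh,x]$ and $\cT_0$, so it is zero. Finally, if $(t,x',\xi')\in\Crit\cap\fL$, then $x'$ is a stratified critical point of $\xi|_\cT$. So $x'=x$, and $\xi'=\xi$ by the same orthogonality.
\end{proof}

Let $\bM=H^*(\MF(\bS)|_{\fL})$. This is a finite-dimensional $\mathbb Z/2$-graded module over $\cH$ and $\Gamma$, with central character $t$. We place $\rho_{\psi_v}(L)$ in parity $\dim\operatorname{supp}P_L$.

\begin{lemma}\label{lem M}
There is a one-dimensional graded representation $\chi$ of $\Gamma$ such that $e_L\bM\cong\chi\otimes\rho_{\psi_v}(L)$ for all $L$.
\end{lemma}
\begin{proof}
Let $\mathcal L$ denote the derived loop space. If an element of a diagonalizable group acts on a smooth variety, its derived fixed locus is the loop space of its classical fixed locus, as one sees on cotangent complexes. So the derived fibre of $\widetilde\Loc\to\Loc$ over $g=t$ is $\coprod_\tau\mathcal L\widetilde V_\tau\to\mathcal LV$. By transversality, $\widetilde\cT_\tau=\mu_\tau^{-1}(\cT)$ is smooth, and the base change to $\mathcal L\cT$ is $\coprod_\tau\mathcal L\widetilde\cT_\tau$. By the Hochschild--Kostant--Rosenberg isomorphism, the pullback of $\bS$ to $\mathcal L\cT$ is therefore
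\begin{equation}\label{eq HKR}
\bigoplus_{\tau,p}R\Gamma(\widetilde\cT_\tau,\Omega^p)[p].
\end{equation}
On it, $\eta_\xi$ acts by a nonzero multiple of $df\wedge$, where $f=\xi\circ\mu_\tau$. The summands indexed by $\tau$ are the generalized weight spaces of $\OO(\Td)$.

Let $P$ be the derived restriction of $\bS$, as a complex on $\Gd\times\g$, to $\{t\}\times\cT$. It is bounded. Let $E$ be the exterior algebra on the $\eta_{\xi'}$ with $\xi'\in\cT_0^\perp$. Then \eqref{eq HKR} is $k\otimes^L_EP$, while $\MF(\bS)|_\fL$ is the standard complex for $\RHom_E(k,P)$ with $\eta_\xi$ added to its differential. Since \eqref{eq HKR} is bounded, $P$ is a finite extension of free $E$-modules. So the norm map identifies $k\otimes_E^LP$ with $\RHom_E(k,P)$, up to the top exterior power in $E$. Thus, up to a twist independent of $\tau$,
\[\bM_\tau\cong H^*\big(\widetilde\cT_\tau,(\Omega^\bullet,df\wedge)\big).\]

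We now use the theorem of Barannikov--Kontsevich and Sabbah (see \cite{OV07,SS14}). For a function with proper critical locus on a smooth quasi-projective variety, the spectral sequence from the cohomology of $(\Omega^\bullet,df\wedge)$ to that of the formal twisted de Rham complex degenerates, and the latter computes the cohomology of the vanishing cycles. Both comparisons are natural, so they respect a finite group of automorphisms. Our critical locus lies over $x$, hence is proper. By proper base change and Theorem \ref{thm KL}(1),
\[\sum_L\dim L_\tau\cdot[e_L\bM]=[\bM_\tau]=\sum_L\dim L_\tau\cdot[\chi\otimes\rho_{\psi_v}(L)]\]
in the representation ring of $\Gamma\times\mathbb Z/2$, for every $\tau$. Theorem \ref{thm KL}(3) gives the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm local}}
Let $\Lambda$ be the completed local ring of $\Crit$ at $y_0$. By Lemma \ref{lem MB}, there is a formal retraction of $\mathfrak X$ onto $\Crit$ whose fibre over $y_0$ contains $\fL$. By the Morse lemma with parameters, $\mathsf w$ is a nondegenerate quadratic form in $2\dim\Gd$ coordinates along the fibres. By Kn\"orrer periodicity \cite{Kno87}, tensoring with the spinor factorization is a $\Lambda$-linear equivalence from $2$-periodic finite free complexes over $\Lambda$ to matrix factorizations on the completion. Let $\mathcal V$ be the minimal complex corresponding to $\bS$.

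The subvariety $\fL$ is smooth, isotropic and of half dimension in the fibre. So its Koszul factorization is the spinor factorization up to shift, and the restriction of the spinor factorization to $\fL$ has one-dimensional cohomology. Hence $\bM\cong\mathcal V\otimes_\Lambda k$ up to shift, compatibly with endomorphisms.

Write $1$ as a sum of orthogonal primitive idempotents in the completion of $\cH$ at $t$, and decompose $\mathcal V$ accordingly. By Lemma \ref{lem M}, each minimal summand lies in one parity. So $\mathcal V$ has zero differential, and the completion of $\cE$ at $y_0$ is the matrix algebra $\End_\Lambda(\mathcal V)$. In particular, the $\Gamma$-equivariant map $\cE_{y_0}\to\End(\bM)$ is bijective. By Lemma \ref{lem M}, $e_{\psi_v}\bM=\chi$, and
\[e_L\cE_{y_0}e_{\psi_v}=\Hom(e_{\psi_v}\bM,e_L\bM)\cong\rho_{\psi_v}(L).\]
This proves the theorem for $n=1$.

In general, restrict $\cE$ to the line $\{(tn^z,x,\xi):z\in k\}\subset\Crit$. The group $\Gamma$ fixes this line, and the central character along it is $t$. Near $z=0$ the restriction is an Azumaya algebra. All points with $z\neq0$ are conjugate under the reductive group $S_{\psi_v}$, so it is Azumaya on the whole line. The ranks of the idempotents and the characters of $\Gamma$ are then independent of $z$. This completes the proof of the theorem. \qed

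\section{Localization at the Arthur points}\label{sec points}

From now on, fix $c$. The parameters $\phi_\psi$, for $\psi\in\Psi(c)$, become isomorphic in every representation of $\Gd$. So they have the same ramified places, and the same nilpotent orbit $O$ of $\xi_\psi=d\psi\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. Put $\partial=\overline O\setminus O$. Assume that $\Sigma$ is nonempty and that these parameters are unramified on $U$. Let $t_u$ be their Satake parameter at a place $u$ of $U$. Put
\[y_\psi=(\phi_\psi,\xi_\psi)\in\mathcal Y,\qquad \cA_\psi=\cA_\Sigma\otimes_{\OO(\mathcal Y)}k_{y_\psi}.\]
The orbit $\Gd y_\psi\cong\Gd/S_\psi$ is affine and stable under scaling of $\xi$.

Choose an infinite set $\cQ=\{u_0,u_1,\dots\}$ of places of $U$, of density zero. Let $\TT$ be the spherical Hecke algebra of the other places of $U$, and let $\fm\subset\TT$ be the maximal ideal given by the $t_u$. Consider a $k$-point $(\sigma,\xi)$ of a support lying over $\fm$. Its Frobenius eigenvalues are $\ell$-adic units, so $\sigma$ extends to the Galois group. By the Chebotarev theorem,
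\begin{equation}\label{eq Cheb}
\text{the semisimple part of $\sigma(\Fr_u)$ is conjugate to $t_u$ for all $u$ in $U$.}
\end{equation}
The results of this section also apply after finitely many places of $\cQ$ are added to $\Sigma$.

\begin{prop}\label{prop points}
Let $Y$ be a support.
\begin{enumerate}
\item If $y_\psi\in Y$, then the reduced orbit $\Gd y_\psi$ is an open subscheme of $Y$.
\item After localization at $\fm$, the locus $\xi\notin\partial$ in $Y$ is a union of such orbits.
\end{enumerate}
Consequently, $H^p(\g\setminus\partial,(\cA_\Sigma)_\fm)$ is $\bigoplus_{\psi\in\Psi(c)}\Ind_{S_\psi}^{\Gd}\cA_\psi$ for $p=0$, and is zero for $p>0$.
\end{prop}
\begin{proof}
For Part (1), write $\xi=\xi_\psi$. A tangent vector is a continuous cocycle $z$ together with $\dot\xi\in\g$, such that
\[|w|\Ad(\phi_\psi(w))\dot\xi-\dot\xi=[\xi,z(w)].\]
The image of $\dot\xi$ in $\g/[\g,\xi]$ has weight $2$, whereas this space has weights at most $0$. So after conjugation $\dot\xi=0$. Then $z$ takes values in the centralizer $\g^\xi$, which has weights at least $0$. The group $H^1$ of the Weil group of $U$ with these coefficients is an extension of the Frobenius invariants of $H^1(U_{\overline{\mathbb F}_q},\g^\xi)$ by the Frobenius coinvariants of $H^0(U_{\overline{\mathbb F}_q},\g^\xi)$. The first space is zero, because this $H^1$ has weights at least $1$ by \cite{Del80}. The second has the dimension of $(\g^\xi)^{W_F}=\mathrm{Lie}\,S_\psi=0$. So $Y$ and the orbit have the same tangent space, which proves Part (1).

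For Part (2), let $Y'$ be the complement of these orbits in $Y$. It is closed and stable under $\Gd\times\Gm$. At each of its points, $\xi$ is nilpotent. Fix a nilpotent $\xi'\notin\partial$, a homomorphism from $\mathrm{SL}_2$ with lower nilpotent $\xi'$ and neutral element $h'$, and its centralizer $M$. Let $Y''\subset Y'$ be the closed set of points $(\sigma,\xi')$ with $\sigma(w)=\sigma_1(w)d_w$ and $\sigma_1(w)\in M$.

Conjugation by the cocharacter $h'$, combined with scaling, contracts the fibre of $Y'$ over $\xi'$ to $Y''$. So this fibre and $Y''$ have the same image in $\operatorname{Spec}\TT$. For a reductive subgroup $M'$, the map $M'^r/\!/M'\to\Gd^r/\!/\Gd$ is finite \cite{Vin96}. Taking $M'=M\cdot h'(\Gm)$, we see that the image of $Y''$ is closed. It remains to show that it does not contain $\fm$.

If it does, there is a point of $Y''$ over $\fm$ with $\sigma_1$ semisimple. At a place $u$ of $U$, the element $\xi_\psi$ has a dense orbit in $V^*$. So \eqref{eq Cheb} gives $\xi'\in\overline O$, and hence $\xi'\in O$. Write the hyperbolic part of $\sigma_1(\Fr_u)$ as $q_u^{\nu/2}$. Then $\nu$ is orthogonal to $h'$, and both $h'$ and $h'+\nu$ are conjugate to $h$. So $\nu=0$. Thus $\sigma_1$ is pure of weight zero and, with the chosen $\mathrm{SL}_2$, defines $\psi'$ with $\Ad\circ\psi'\cong\Ad\circ\psi$. Hence $\psi'\in\Psi(c)$, and our point is $y_{\psi'}\notin Y'$, a contradiction.
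\end{proof}

Let $L=\boxtimes_{v\in\Sigma}L_v$ be a simple module. Put $e_L=\prod_ve_{L_v}$ and $e_\psi=\prod_ve_{\psi_v}$. If inertia at some $v\in\Sigma$ does not act unipotently, then $\cA_\psi=0$ by Proposition \ref{prop functor}, and we omit the corresponding terms.

\begin{thm}\label{thm factor}
There is an isomorphism, equivariant for the Hecke algebra of $K_0$,
\[\bigoplus_{\psi\in\Psi(c)}e_L\cA_\psi^{S_\psi}\cong\bigoplus_{\psi\in\Psi(c)}\Big(e_\psi\cA_\psi\otimes\bigotimes_{v\in\Sigma}\rho_{\psi_v}(L_v)\Big)^{S_\psi}.\]
\end{thm}
\begin{proof}
By \eqref{eq comparison}, the algebras $\cE_v$, for $v\in\Sigma$, act on
\[\bigoplus_WH^*\FF(\bS_\Sigma\otimes W)\otimes W^*=\Ind_{\Gd}^{\Gd^\Sigma}\cA_\Sigma.\]
These actions commute in the graded sense, and they commute with $\TT$, with the $\xi_v$ and with the Hecke algebra of $K_0$. Localize at $\fm$ and restrict to $\xi_v\notin\partial$. By Proposition \ref{prop points}, we obtain actions on
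\[\mathcal M=\bigoplus_\psi\Ind_{S_\psi}^{\Gd^\Sigma}\cA_\psi.\]

Each $y_\psi$ has an image in $\prod_v\mathfrak X_v$, whose components have the form $(tn,x,\xi)$ by \eqref{eq tn}. Let $z$ be one such image, with stabilizer $Z\subset\Gd^\Sigma$. The fibre of $\mathcal M$ at $z$ is
\[\mathcal M_z=\bigoplus\Ind_{S_\psi}^Z\cA_\psi.\]
Here the sum is over the $\psi$ whose image is conjugate to $z$, and $S_\psi$ is embedded in $Z$ by that conjugation. By Theorem \ref{thm local}, $\cE_{z_v}$ is a matrix algebra and $e_{\psi_v}$ has rank one. Hence multiplication is a $Z$-equivariant isomorphism
\[\Big(\bigotimes_ve_{L_v}\cE_{z_v}e_{\psi_v}\Big)\otimes e_\psi\mathcal M_z\xrightarrow{\ \sim\ }e_L\mathcal M_z.\]
Take $Z$-invariants, and apply Frobenius reciprocity and Theorem \ref{thm local} with $\Gamma=S_\psi$. Summing over the conjugacy classes of $z$ gives the theorem.
\end{proof}

\section{The discrete spectrum}\label{sec discrete}

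The goal of this section is the following theorem. Note that $C_\Sigma=\cA_\Sigma^{\Gd}$ maps to $\cA_\psi^{S_\psi}$.

\begin{thm}\label{thm L2}
The map $C_\Sigma\to\bigoplus_{\psi\in\Psi(c)}\cA_\psi^{S_\psi}$ is surjective. It has the same kernel as the orthogonal projection of $C_\Sigma$ onto $L^2(c)^{K_\Sigma}$.
\end{thm}

\subsection{Good weights}\label{sec good}
Fix a place $u$ of $U$, so that $x=0$ and $t=s\,q^{h/2}$. We call a weight $\tau\in\Td$ \emph{good} if $|\lambda(\tau)|\le1$ for all dominant characters $\lambda$ of $\Td$. The other weights in the class of $t$ are called \emph{bad}. The weight of the trivial representation is good. In terms of normalized Jacquet modules, a good exponent is one whose real part is a non-positive combination of simple roots of $G$.

\begin{lemma}\label{lem good}\
\begin{enumerate}
\item If $\rho_{\psi_u}(L)\ne0$, then all weights of $L$ are good. This applies to the spherical module.
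\item Let $k'\supset k$ be an algebraically closed field with a valuation trivial on $k$. Let $g\in\Gd(k')$ and $\xi'\in\g(k')\setminus O(k')$ satisfy $\Ad(g)\xi'=q^{-1}\xi'$. Suppose that the invariant functions of $g$ are integral and reduce to those of $t$. Then there is a Borel subgroup $B\ni g$ with $\xi'\in\fb$, such that $g_B$ reduces to a bad weight.
\end{enumerate}
\end{lemma}
\begin{proof}
For Part (1), suppose that $L_\tau\ne0$. Then $\xi\circ\mu_\tau$ has a critical point. So $\xi$ is orthogonal to $V\cap\fn$ for some $B\ni t$ with $t_B=\tau$, which means that $\xi\in\fn$. The $B$-highest vector of any irreducible representation is then killed by the lowering operator $\xi$. So its $h$-weight is at most $0$, and $\tau$ is good.

For Part (2), suppose first that $g=t$. As $H$ has finitely many orbits on $V^*$, we may assume that $\xi'$ is defined over $k$. By the graded Jacobson--Morozov theorem, $\xi'$ is the lower nilpotent of a triple in $\g^s$, with neutral element $h'$, which is centralized by $\nu=h-h'$. Since $\xi'\notin O$, we have $\nu\ne0$, so $(h,\nu)=(\nu,\nu)>0$. Choose $B\ni t$, with $\xi'\in\fb$, inside the parabolic subgroup on which $\nu\ge0$. Then $\nu$ is dominant for $B$, so $t_B$ is bad.

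In general, conjugate $g$ so that its semisimple part lies in a maximal torus containing $t$ and reduces to $t$. A root with value $1$ or $q^{-1}$ on this semisimple part has the same value on $t$. So $\xi'\in V^*(k')$, and $a=t^{-1}g$ centralizes $t$ and $\xi'$. The eigenvalues of $a$ reduce to $1$, so they generate a torsion-free group. Hence the Zariski closure of $\langle a\rangle$ is connected. By the first case, the projective variety $\{B\ni t:t_B=\tau,\ \xi'\in\fb\}$ is nonempty for some bad $\tau$. By Borel's theorem, $a$ fixes a point $B$ of it. This $B$ has the required properties.
\end{proof}

\subsection{Three lemmas}\label{sec lemmas}
Let $Q\subset\cQ$ be finite. Let $\Gm$ scale all the $x_u$ for $u\in Q$, and let $(n)$ be the twist for which $x_u$ is a map $W\to W(-1)$. Let $\cC_Q^{\mathrm{gr}}$ be the thick subcategory of $\Gd^Q\times\Gm$-equivariant coherent complexes generated by the $\bS_Q\otimes W(n)$.

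Choose $d$ divisible by the degrees $d_u$ of all $u\in Q$. The element $(g_u^{d/d_u})_u$ multiplies each $x_u$ by $q^d$. Combined with the inverse scaling, it defines a natural automorphism $\theta$ of the ungraded object underlying any $\cG\in\cC_Q^{\mathrm{gr}}$. This automorphism is the identity on $\bK_Q$, and also on $\bS_Q$, which comes from the structure sheaf of a derived fixed locus. So all maps between these two objects are graded. On $H^j\FF(\bS_\Sigma\boxtimes\bS_Q\otimes W(n))$, it acts as the total $q^d$-Frobenius with Tate twist $(n)$. In particular, it acts locally finitely on all values of $H^*\FF$.

Define $\FF^\circ(\cG)$ to be the direct summand of $\FF(\bS_\Sigma\boxtimes\cG)_\fm$ on which the eigenvalues of $\theta$ have absolute value $1$. This is an exact functor. It is independent of $d$ and compatible with enlarging $Q$.

\begin{lemma}\label{lem weights}
The complex $\FF^\circ(\bS_Q\otimes W(n))$ lies in degrees at least $2n$.
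\end{lemma}
\begin{proof}
Consider $H^j_{Q,W}$ at level $K_{\Sigma\cup Q}$. We must show that $(\Fr_u^{d/d_u})_u$ has weights at most $j$ on its localization at $\fm$. By Nakayama's lemma, it suffices to treat the finite-dimensional space $H^j_{Q,W}/\fm$.

By the Eichler--Shimura relations and the Chebotarev theorem, the kernel of $\phi_\psi$ acts unipotently on each leg. Being normal, it acts trivially on the irreducible constituents. So these are unramified at $Q$. They are pure by \cite{Laf02}. Their weights can therefore be read at places outside the level, where Theorem \ref{thm shtukas}(2) applies.
\end{proof}

Put
\begin{align*}
\kappa(\cG)&=\bigoplus_{W,n}\RHom\big(\cG,\bK_Q\otimes W(n)[2n]\big)\otimes W^*,\\
\bA_Q&=\bigoplus_{W,n}\FF^\circ\big(\bK_Q\otimes W(n)[2n]\big)\otimes W^*.
\end{align*}
These are $\Gd^Q\times\Gm$-equivariant dg modules over $R_Q=\kappa(\bK_Q)=\bigotimes_{u\in Q}R_u$. The functor $\kappa$ takes external products to tensor products. By Lemma \ref{lem weights}, $\bA_Q$ lies in degrees at least $0$.

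\begin{lemma}\label{lem Koszul}\
\begin{enumerate}
\item $R_u$ is the Koszul algebra, in non-positive degrees, of the equation $\Ad(g)\xi=q_u^{-1}\xi$ on $\Gd\times\g$. The module $\kappa(\bS_u)$ consists of the derived global functions on the derived scheme of triples $(g,\xi,B)$ with $g\in B$, $\xi\in\fb$, and the same equation in $\fb$.
\item For $\cG\in\cC_Q^{\mathrm{gr}}$, the natural map $\FF^\circ(\cG)\to\RHom_{R_Q}(\kappa(\cG),\bA_Q)$ to the equivariant $\RHom$ is an isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is linear Koszul duality (compare \cite{MR10}). The algebra of functions on $\Loc$ is $\Sym\mathcal X$ over $\OO(\Gd)$, with $\mathcal X=[\g^*\to\g^*]$, and $\bK$ is its augmentation module. So the derived endomorphisms of $\bK$ are $\Sym(\mathcal X^\vee[-1])$.

Let $p:\{(g,B):g\in B\}\to\Gd$ be the projection. It is proper, and $p^!\OO=\OO$. The algebra of $\widetilde\Loc$ is $p^*\Sym\mathcal X\otimes_{\Sym\mathcal Z}\OO$, with $\mathcal Z=[\fn^\perp\to\fn^\perp]$. By adjunction, the non-equivariant $\RHom(\bS,\bK)$ is $R\Gamma(\Sym(\mathcal Z^\vee[-1]))$. Since $\fn^\perp=\fb$, the shift by $[2n]$ gives Part (1).

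The map in Part (2) is an isomorphism for $\cG=\bK_Q\otimes W(n)$. Since $\Gd^Q$ is smooth and affine, it is then an isomorphism for all objects supported on $x=0$. Let $W_r$ be the space of homogeneous polynomials of degree $r$ in the $x_u$. Tensoring $\cG=\bS_Q\otimes W(n)$ with the Koszul complex of $W_r$ gives an object $\cG_r$ supported on $x=0$. The fibre of $\cG\to\cG_r$ is an iterated extension of the objects
\[\cG\otimes\textstyle\bigwedge^aW_r\,(ar)[a-1],\qquad a\ge1.\]
Both functors send these objects to degrees at least $2r-b$, with $b$ independent of $r$ and $a$. For the first functor this is Lemma \ref{lem weights}. For the second it holds because $\kappa(\bS_Q)$ is bounded above and $\bA_Q$ is bounded below. Letting $r\to\infty$ proves Part (2) for the generators, hence in general.
\end{proof}

The third lemma is a form of tensor nilpotence. We include its proof for completeness.

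\begin{lemma}\label{lem nilpotence}
Let $\Lambda$ be a noetherian ring and $Z\subset\operatorname{Spec}\Lambda$ a closed set. Let $J_i\to\Lambda$, for $i\ge1$, be maps in $D^-_{\mathrm{coh}}(\Lambda)$ which become zero over the residue field of every point of $Z$. For each $E\in D^b_{\mathrm{coh}}(\Lambda)$ supported on $Z$ and each $a$, there is $b\geq a$ such that $E\otimes^LJ_a\otimes^L\dots\otimes^LJ_b\to E$ is zero.
\end{lemma}
\begin{proof}
Call $E$ \emph{null} if it has this property. Suppose that the map for some range $[a,b]$ factors through a null object. Then it becomes zero after adding a further range $[b+1,b']$. It follows that null objects are closed under extensions.

By noetherian induction, it suffices to treat $E=\Lambda/\mathfrak p$ with $\mathfrak p\in Z$, assuming that objects with smaller support are null. The map $E\otimes^LJ_a\to E$ vanishes after localization at $\mathfrak p$. So it is killed by some $z\notin\mathfrak p$. Hence it factors through $(E/zE)[-1]$, which is null.
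\end{proof}

\subsection{Vanishing on the boundary}\label{sec vanishing}
For $i\ge1$, choose $\vartheta_i\in\OO(\Td)$ which vanishes at the good weights in the class of $t_{u_i}$ and at none of the bad ones. By Lemma \ref{lem Koszul}(1), the function $\vartheta_i(g_B)$ defines a map
\[\beta_i:\bS_{u_i}\to\bK_{u_i}.\]
It is the composite of $\vartheta_i\in\End(\bS_{u_i})$ with a fixed map $\bS_{u_i}\to\bK_{u_i}$. Put
\[\cF_i=\mathrm{Cone}(\beta_1)\boxtimes\dots\boxtimes\mathrm{Cone}(\beta_i),\qquad J_i=\kappa(\mathrm{Cone}(\beta_i)).\]
We put $\bK$ at each place which is not displayed. So there are maps $\cF_0\to\cF_1\to\cdots$, where $\cF_0$ is the empty product. Also $J_i$ is the fibre of $\vartheta_i:R_{u_i}\to\kappa(\bS_{u_i})$.

The place $u_0$ is used to remove the boundary. For a finitely generated graded equivariant $\OO(\g)$-module $E$, a finite free resolution gives an object $\bK\langle E\rangle$ at $u_0$ with $\kappa(\bK\langle E\rangle)=E\otimes^L_{\OO(\g)}R_{u_0}$. Let $\cI\subset\OO(\g)$ be the ideal of $\partial$.

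\begin{prop}\label{prop vanishing}
For every $r$, we have $\varinjlim_iH^*\FF^\circ\big(\bK\langle\OO(\g)/\cI^r\rangle\boxtimes\cF_i\big)=0$.
\end{prop}
\begin{proof}
Put $Q_i=\{u_0,\dots,u_i\}$ and $E=\kappa(\bK\langle\OO(\g)/\cI^r\rangle)$. By Lemma \ref{lem Koszul}(2), we must show that
\begin{equation}\label{eq limit}
\varinjlim_i\Ext^*_{R_{Q_i}}(E\otimes J_1\otimes\dots\otimes J_i,\ \bA_{Q_i})=0.
\end{equation}
The first argument is bounded above, with finitely generated cohomology. So each class comes from some truncation $\tau^{\le a}\bA_{Q_i}$. Truncations are compatible with the transition maps, and all the $\bA_{Q_i}$ lie in degrees at least $0$. By induction on $a$, it suffices to prove \eqref{eq limit} with $H^a(\bA_{Q_i})$ in place of $\bA_{Q_i}$.

By Proposition \ref{prop functor}, $H^a(\bA_{Q_i})$ is a direct summand of $\Ind_{\Gd}^{\Gd^{Q_i}}(\cA_\Sigma)_\fm$, compatibly in $i$. Here $R_u$ acts through $(\sigma(\Fr_u),\xi)$. So we may use this induced module instead. Any given class comes from a finitely generated graded $\Gd$-stable submodule $M\subset\cA_\Sigma$. Let $Y$ be its support, and put $\Lambda=\OO(Y)_\fm$. By adjunction, the class is an equivariant map
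\[E_\Lambda\otimes^LJ_{1,\Lambda}\otimes^L\dots\otimes^LJ_{i,\Lambda}\to M_\fm[j],\]
where the subscript denotes derived base change. The groups are reductive, so vanishing may be checked after forgetting equivariance.

The complex $E_\Lambda$ is perfect and supported on $Z=\{\xi\in\partial\}$. Take a point of $Z$ with values in an algebraically closed field $k'$. Choose a valuation ring of $k'$ dominating the image of $\TT_\fm$. Since $\OO(Y)^{\Gd\times\Gm}$ is finite over $\TT$, statement \eqref{eq Cheb} shows that Lemma \ref{lem good}(2) applies to $(g,\xi)=(\sigma(\Fr_{u_l}),\xi)$, for every $l\ge1$. So this point lifts to a triple $(g,\xi,B)$ with $\vartheta_l(g_B)\ne0$. Evaluation at this triple splits the map $k'\to\kappa(\bS_{u_l})\otimes^Lk'$. Hence $J_l\otimes^Lk'\to k'$ is zero. Lemma \ref{lem nilpotence}, with the range starting at $i+1$, shows that the class dies in the limit.
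\end{proof}

\begin{prop}\label{prop presentation}
Replace $\vartheta_1,\vartheta_2,\dots$ successively by any sufficiently high powers. Then
\[(C_\Sigma)_\fm\Big/\sum_i\beta_i(C_{\Sigma\cup\{u_i\}})_\fm\ \xrightarrow{\ \sim\ }\ \bigoplus_{\psi\in\Psi(c)}\cA_\psi^{S_\psi}.\]
\end{prop}
\begin{proof}
Put $\FF^\infty(\cG)=\varinjlim_r\FF^\circ(\bK\langle\cI^r\rangle\boxtimes\cG)$. The triangles
\[\bK\langle\OO(\g)/\cI^r\rangle\to\bK\to\bK\langle\cI^r\rangle\]
and Proposition \ref{prop vanishing} give
\begin{equation}\label{eq two limits}
\varinjlim_iH^*\FF^\circ(\cF_i)\xrightarrow{\ \sim\ }\varinjlim_iH^*\FF^\infty(\cF_i).
\end{equation}

First we compute $\FF^\infty(\cF_0)$. For any $\OO(\g)$-module $M$, we have $\varinjlim_r\Ext^p(\cI^r,M)=H^p(\g\setminus\partial,M)$. So by Proposition \ref{prop points} the spectral sequence of the free resolutions degenerates in the limit, and
\begin{equation}\label{eq infinity}
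H^*\FF^\infty(\cF_0)=\bigoplus_\psi\cA_\psi^{S_\psi}.
\end{equation}
Taking the summand defined by $\theta$ loses nothing here. Indeed, $\theta$ fixes the product of an invariant section with an equivariant polynomial in $\xi$, by the equation of $\mathcal Y$. By Lemma \ref{lem Koszul}(2), the space \eqref{eq infinity} lies in degrees at least $0$.

Formula \eqref{eq infinity} also holds with Iwahori level at $u_1,\dots,u_i$. At that level, a power of $\vartheta_i$ kills the right side, by Theorem \ref{thm factor} and Lemma \ref{lem good}(1). So a power of $\vartheta_i$ kills $H^*\FF^\infty(\cF_{i-1}\boxtimes\bS_{u_i})$. After replacing $\vartheta_i$ by such a power, the map $H^*\FF^\infty(\cF_{i-1})\to H^*\FF^\infty(\cF_i)$ is injective. Thus \eqref{eq infinity} injects into the right side of \eqref{eq two limits}.

On the other hand, $\FF^\circ(\cF_i)$ is the total complex of a cube of spaces of automorphic functions. So the left side of \eqref{eq two limits} lies in degrees at most $0$, and its part of degree $0$ is the quotient in the statement. Hence \eqref{eq infinity} lies in degree $0$. The isomorphism \eqref{eq two limits} in degree $0$ factors through the injection of \eqref{eq infinity}, which proves the proposition.
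\end{proof}

\subsection{Proof of Theorem \ref{thm L2}}
The space $\bigoplus_\psi\cA_\psi^{S_\psi}$ is killed by $\fm$. By Proposition \ref{prop presentation}, it is therefore a quotient of $C_\Sigma/\fm$, and so it is finite-dimensional. Its dual is a space $\mathcal D$ of automorphic forms.

Call a $K_\Sigma$-invariant automorphic form \emph{good} if it vanishes on $\fm^aC_\Sigma$ for some $a$, and if it generates a representation with only good exponents at each $u_i$, $i\ge1$. The second condition is unchanged by passing to contragredients. A good form vanishes on the images of the $\beta_i$ when the powers are high enough, so it lies in $\mathcal D$. Conversely, the elements of $\mathcal D$ are good, by Theorem \ref{thm factor} at level $K_{\Sigma\cup\{u_i\}}$ and Lemma \ref{lem good}(1). By the same lemma, the complex conjugates of the elements of $L^2(c)^{K_\Sigma}$ are good. It remains to show that a good form $\varphi$ is square-integrable.

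An exponent of the constant term of $\varphi$ along a standard parabolic subgroup $P$ gives, at $u_1$, a central exponent of a Jacquet module. So its real part is a non-positive combination of simple roots. If no proper $P$ has a unitary exponent, then $\varphi$ is square-integrable by Langlands' criterion \cite[I.4.11]{MW95}.

Otherwise, choose $P$ minimal with a unitary exponent, and let $M$ be its Levi subgroup. Take a nonzero eigenvector with this exponent among the combinations of translates of the constant term by the centre of $M$. By minimality and the same criterion, it is square-integrable on $M$ modulo the centre. So it has a nonzero component $\varphi'$ in $\Ind_P^G\pi_M$, for an irreducible discrete automorphic representation $\pi_M$. The exponents of $\pi_{M,u_i}$ are good and unitary on the centre of $M$. Hence their real parts are non-positive combinations of simple roots of $M$. By the geometric lemma, all exponents of $\Ind_P^G\pi_{M,u_i}$ are good.

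Restrict the Eisenstein series $E(\varphi',s)$ to a generic line through $s=0$, on which it is meromorphic and nonzero \cite[IV.1]{MW95}. Each Laurent coefficient at $0$ generates, at $u_i$, a representation whose constituents occur in $\Ind_P^G\pi_{M,u_i}$. It also vanishes on some $\fm^aC_\Sigma$. So all Laurent coefficients lie in $\mathcal D$, and hence so does $E(\varphi',s)$. But the Hecke eigenvalues of $E(\varphi',s)$ vary with $s$. This contradiction completes the proof of the theorem. \qed

\section{Proof of Theorem \ref{main}}\label{sec proof}

Choose $K_0$ with $\pi_0^{K_0}\ne0$. Let $\Sigma$ be as in \S\ref{sec points}, and large enough that $\pi$ is unramified on $U$. Then $m(\pi)$ is the multiplicity of $\pi_0^{K_0}$ in $e_L\,L^2(c)^{K_\Sigma}$, where $L=\boxtimes_{v\in\Sigma}\pi_v$. By Theorems \ref{thm L2} and \ref{thm factor},
\begin{equation}\label{eq final}
e_L\,L^2(c)^{K_\Sigma}\cong\bigoplus_{\psi\in\Psi(c)}\Big(e_\psi\cA_\psi\otimes\bigotimes_{v\in\Sigma}\rho_{\psi_v}(\pi_v)\Big)^{S_\psi}.
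\end{equation}
At a place $u$ of $U$, the module $L_{\psi_u}$ is spherical, and we may take $e_{\psi_u}$ to be the hyperspecial idempotent. So $e_\psi\cA_\psi$ does not change when $\Sigma$ is enlarged. For large $\Sigma$, the factors $\rho_{\psi_v}(\pi_v)$ with $v\notin\Sigma_0\cup\Sigma$ are trivial.

Let $\eta$ be an irreducible representation of $S_\psi$. Suppose that its dual occurs in $\bigotimes_{v\notin\Sigma_0}\rho_{\psi_v}(\pi_v)$ for some choice of the $\pi_v$. Then $\Hom_{S_\psi}(\eta,e_\psi\cA_\psi)$ is finite-dimensional by \eqref{eq final}. Let $n_\eta$ be the Jordan--H\"older multiplicity of $\pi_0^{K_0}$ in it. For the other $\eta$, put $n_\eta=0$. Then
\[N_\psi(\pi_0)=\bigoplus_\eta\eta^{\oplus n_\eta}\]
is independent of the $\pi_v$, and \eqref{eq final} gives \eqref{formula}. This completes the proof of the theorem. \qed

\section{Closure ordering and automorphy of ABV-packets}\label{sec applications}

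We first obtain, for automorphic local components and groups of any type, the two properties studied in \cite{HLLZ25}.

\begin{cor}
Let $\pi$ be in the class $c$, with $m(\pi)>0$. There is $\psi\in\Psi(c)$ with the following properties.
\begin{enumerate}
\item Every Iwahori-spherical component $\pi_v$ lies in $\Pi_{\psi_v}^{\mathrm{ABV}}$. In particular, $\phi_{\pi_v}\ge_C\phi_{\psi_v}$.
\item If one such component is generic, then $\psi$ is trivial on $\mathrm{SL}_2$, and all Iwahori-spherical components of $\pi$ are tempered.
\end{enumerate}
\end{cor}
\begin{proof}
Let $\Sigma_0$ be the set of places where $\pi$ is not Iwahori-spherical, and choose $\psi$ with a nonzero term in \eqref{formula}. Then $\rho_{\psi_v}(\pi_v)\ne0$ for $v\notin\Sigma_0$. So $x$ lies in the support of $P_{\pi_v}$, which proves Part (1).

A generic module corresponds to the constant sheaf on $V$ \cite{Ree02}, whose characteristic variety is the zero section. So in Part (2) we get $\xi_\psi=0$. At each $v\notin\Sigma_0$, the orbit of $x$ is then open, and Part (1) gives $\phi_{\pi_v}=\phi_{\psi_v}$. This parameter is bounded, so $\pi_v$ is tempered by \cite{KL87}.
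\end{proof}

In the other direction, Theorem \ref{main} produces automorphic representations.

\begin{cor}
Let $\pi$ and $\pi'$ be as in Theorem \ref{main}, with the same $\pi_0$.
\begin{enumerate}
\item Suppose that $\psi$ contributes to $m(\pi)$ in \eqref{formula}. If every irreducible $S_\psi$-constituent of $\bigotimes_{v\notin\Sigma_0}\rho_{\psi_v}(\pi_v)$ occurs in $\bigotimes_{v\notin\Sigma_0}\rho_{\psi_v}(\pi'_v)$, then $m(\pi')>0$.
\item Suppose that $\Psi(c)=\{\psi\}$, that $S_\psi$ is the centre of $\Gd$, and that $\pi'_v=L_{\psi_v}$ for all $v\notin\Sigma_0$. Then
\[m(\pi)=m(\pi')\prod_{v\notin\Sigma_0}\dim\rho_{\psi_v}(\pi_v).\]
\item Suppose that $\Sigma_0=\emptyset$, and that $\psi$ is trivial on the Galois group and given by a distinguished nilpotent orbit. Then
\[m(\pi)\ge\dim\Big(\bigotimes_v\rho_{\psi_v}(\pi_v)\Big)^{S_\psi}.\]
\end{enumerate}
\end{cor}
\begin{proof}
Part (1) is immediate from \eqref{formula}. For Part (2), the centre acts trivially on $\mu_{\tau*}k$, hence on every $\rho_{\psi_v}(\pi_v)$. In Part (3), we have $\Psi(c)=\{\psi\}$. The everywhere unramified representation with parameter $\phi_\psi$ occurs in the residual spectrum \cite{KO22}. By \eqref{formula}, $N_\psi$ therefore contains the trivial representation, which gives the inequality.
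\end{proof}

\begin{thebibliography}{CFMMX22}
\bibitem[ABV92]{ABV92} J. Adams, D. Barbasch and D. Vogan, \emph{The Langlands classification and irreducible characters for real reductive groups}, Progr. Math. 104, Birkh\"auser, 1992.
\bibitem[Art89]{Art89} J. Arthur, Unipotent automorphic representations: conjectures, Ast\'erisque 171--172 (1989).
\bibitem[Art13]{Art13} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem[BCHN23]{BCHN23} D. Ben-Zvi, H. Chen, D. Helm and D. Nadler, Between coherent and constructible local Langlands correspondences, arXiv:2302.00039.
\bibitem[BCHN24]{BCHN24} D. Ben-Zvi, H. Chen, D. Helm and D. Nadler, Coherent Springer theory and the categorical Deligne--Langlands correspondence, Invent. Math. 235 (2024).
\bibitem[Bez16]{Bez16} R. Bezrukavnikov, On two geometric realizations of an affine Hecke algebra, Publ. Math. IH\'ES 123 (2016).
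\bibitem[BF08]{BF08} R. Bezrukavnikov and M. Finkelberg, Equivariant Satake category and Kostant--Whittaker reduction, Mosc. Math. J. 8 (2008).
\bibitem[CG97]{CG97} N. Chriss and V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
\bibitem[CFMMX22]{CFMMX22} C. Cunningham, A. Fiori, A. Moussaoui, J. Mracek and B. Xu, Arthur packets for $p$-adic groups by way of microlocal vanishing cycles of perverse sheaves, with examples, Mem. Amer. Math. Soc. 276 (2022).
\bibitem[CH+26]{CH+26} C. Cunningham, A. Hazeltine, B. Liu, C.-H. Lo, M. Ray, B. Xu and J. Sch\"urmann, Geometrization of Kottwitz--Shelstad transfer and Vogan's conjecture on local Arthur packets, arXiv:2611.03342.
\bibitem[Del80]{Del80} P. Deligne, La conjecture de Weil II, Publ. Math. IH\'ES 52 (1980).
\bibitem[EX24]{EX24} A. Eteve and C. Xue, Nearby cycles commute with proper direct image on stacks of shtukas, arXiv:2409.16474.
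\bibitem[EM97]{EM97} S. Evens and I. Mirkovi\'c, Fourier transform and the Iwahori--Matsumoto involution, Duke Math. J. 86 (1997).
\bibitem[Gai01]{Gai01} D. Gaitsgory, Construction of central elements in the affine Hecke algebra via nearby cycles, Invent. Math. 144 (2001).
\bibitem[GLR26]{GLR26} D. Gaitsgory, V. Lafforgue and S. Raskin, Tempered vs generic automorphic functions and the canonical filtration on automorphic functions, arXiv:2603.26925.
\bibitem[HLLZ25]{HLLZ25} A. Hazeltine, B. Liu, C.-H. Lo and Q. Zhang, The closure ordering conjecture on local Arthur packets of classical groups, J. Reine Angew. Math. 823 (2025), 1--60.
\bibitem[Isi13]{Isi13} M. U. Isik, Equivalence of the derived category of a variety with a singularity category, Int. Math. Res. Not. (2013).
\bibitem[KL87]{KL87} D. Kazhdan and G. Lusztig, Proof of the Deligne--Langlands conjecture for Hecke algebras, Invent. Math. 87 (1987).
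\bibitem[KO22]{KO22} D. Kazhdan and A. Okounkov, On the unramified Eisenstein spectrum, arXiv:2203.03486.
\bibitem[Kn\"o87]{Kno87} H. Kn\"orrer, Cohen--Macaulay modules on hypersurface singularities I, Invent. Math. 88 (1987).
\bibitem[Laf02]{Laf02} L. Lafforgue, Chtoucas de Drinfeld et correspondance de Langlands, Invent. Math. 147 (2002).
\bibitem[Laf18]{Laf18} V. Lafforgue, Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale, J. Amer. Math. Soc. 31 (2018).
\bibitem[LZ18]{LZ18} V. Lafforgue and X. Zhu, D\'ecomposition au-dessus des param\`etres de Langlands elliptiques, arXiv:1811.07976.
\bibitem[Mac26]{Mac26} M. J. Mackie, Weights and characters for affine Hecke algebras, arXiv:2607.10010.
\bibitem[MR10]{MR10} I. Mirkovi\'c and S. Riche, Linear Koszul duality, Compos. Math. 146 (2010).
\bibitem[MW95]{MW95} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
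\bibitem[OV07]{OV07} A. Ogus and V. Vologodsky, Nonabelian Hodge theory in characteristic $p$, Publ. Math. IH\'ES 106 (2007).
\bibitem[OAI26]{OAI26} OpenAI, Global Arthur enhancements of cuspidal excursion parameters, preprint, October 2026, github.com/openai/math.
\bibitem[Ree02]{Ree02} M. Reeder, Isogenies of Hecke algebras and a Langlands correspondence for ramified principal series representations, Represent. Theory 6 (2002).
\bibitem[SS14]{SS14} C. Sabbah and M. Saito, Kontsevich's conjecture on an algebraic formula for vanishing cycles of local systems, Algebr. Geom. 1 (2014).
\bibitem[Sal23]{Sal23} A. Salmon, Unipotent nearby cycles and the cohomology of shtukas, Compos. Math. 159 (2023).
\bibitem[Tam26]{Tam26} G. K.-F. Tam, A conjectural construction of Arthur packets in Fargues--Scholze's categorical local Langlands correspondence, arXiv:2608.24341.
\bibitem[UAR26]{UAR26} \emph{The unramified Arthur--Ramanujan conjecture}, arXiv:2612.29494.
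\bibitem[Vin96]{Vin96} E. B. Vinberg, On invariants of a set of matrices, J. Lie Theory 6 (1996).
\bibitem[Vog93]{Vog93} D. Vogan, The local Langlands conjecture, Contemp. Math. 145 (1993).
\bibitem[Xue20a]{Xue20a} C. Xue, Finiteness properties of cohomology groups of stacks of shtukas as modules over Hecke algebras, and applications, \'Epijournal G\'eom. Alg\'ebrique 4 (2020).
\bibitem[Xue20b]{Xue20b} C. Xue, Smoothness of cohomology sheaves of stacks of shtukas, arXiv:2012.12833.
\bibitem[Zhu25]{Zhu25} X. Zhu, Tame categorical local Langlands correspondence, arXiv:2504.07482.
\end{thebibliography}

\end{document}
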